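\documentclass[10pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{propo}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{claim}[theo]{Claim}
\newtheorem{quest}[theo]{Question}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\su}{\subseteq}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\yes}{\mathrm{yes}}
\newcommand{\no}{\mathrm{no}}

\title{Lower bounds for testing arithmetic triangle-freeness\\ with two-sided error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Green showed that triangle-freeness of a subset of a finite abelian group can be tested with a number of queries depending only on the distance parameter $\eps$. The known superlinear lower bounds in $1/\eps$ apply to testers with one-sided error. We prove the first such bounds for testers with two-sided error. In $\F_2^n$ we determine the exponent for non-adaptive testers: the query complexity is $\eps^{-6.619\ldots+o(1)}$, whether the error is one-sided or two-sided. We also show that fully adaptive two-sided testers need $\Omega(\eps^{-3/2})$ queries. In cyclic groups of large prime order we prove a superpolynomial lower bound, which holds even if $o(\sqrt{\log(1/\eps)})$ rounds of adaptive queries are allowed.
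\end{abstract}

\section{Introduction}

Let $G$ be a finite abelian group. A \emph{triangle} is a triple $(x,y,z)\in G^3$ with $x+y+z=0$. A set $A\su G$ is \emph{triangle-free} if $A^3$ contains no triangle. It is \emph{$\eps$-far} from triangle-free if at least $\eps|G|$ of its elements must be deleted to make it triangle-free. Green's arithmetic removal lemma \cite{green} says that an $\eps$-far set contains at least $\delta|G|^2$ triangles, where $\delta>0$ depends only on $\eps$. For $G=\F_2^n$, the optimal exponent was found by Fox and Lov\'asz. Put
$$c=\frac53-\log 3=0.0817\ldots\qquad\text{and}\qquad C=1+\frac1c=13.239\ldots,$$
and call two triples \emph{disjoint} if they differ in each of the three positions.

\begin{theo}[{\cite[Theorem 3]{foxlovasz}}]\label{theo-fl}
Let $0<\eta<1$ and $X,Y,Z\su\F_2^n$. If $X\times Y\times Z$ contains at least $\eta 2^n$ pairwise disjoint triangles, then it contains at least $\eta^C4^n$ triangles.
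\end{theo}

Much of the interest in these bounds comes from property testing. An \emph{$\eps$-tester} is a randomized algorithm that makes membership queries to an unknown set $A\su G$. It must accept with probability at least $2/3$ if $A$ is triangle-free, and reject with probability at least $2/3$ if $A$ is $\eps$-far from triangle-free. Such a tester is said to have \emph{two-sided error}. It has \emph{one-sided error} if it never rejects a triangle-free set. Following Canonne and Gur \cite{canonnegur}, we measure adaptivity in rounds: a tester uses \emph{$r$ rounds} if its queries come in $r$ batches, each of which may depend on the answers to the earlier batches. Testers with one round are \emph{non-adaptive}. Let $Q_r(G,\eps)$ be the least number of queries, in the worst case, of an $\eps$-tester with two-sided error and $r$ rounds. Let $Q(G,\eps)$ be the same quantity with no restriction on the number of rounds.

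The \emph{canonical tester} samples independent random triangles of $G$ and rejects if one of them lies in $A$. Bhattacharyya and Xie \cite{bx} proved the first non-trivial lower bound for this tester in $\F_2^n$. They also gave a reduction from general one-sided testers to the canonical one, losing a square root, and obtained the exponent $2.423$ for one-sided error. Fu and Kleinberg \cite{fukleinberg} raised this exponent to $C/2=6.619\ldots$; see also Haviv and Xie \cite{havivxie}.

These arguments rest on the fact that a one-sided tester can reject only after seeing a triangle. They leave open the case of two-sided error, where the tester may reject on statistical evidence. For dense graphs, the corresponding gap between Alon's one-sided lower bounds \cite{alon} and two-sided error was closed by Alon and Shapira \cite{alonshapira}. In the arithmetic setting we know of no earlier two-sided lower bound better than the trivial $\Omega(1/\eps)$.

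Our first result settles the problem for non-adaptive testers of Boolean functions. Here and in Theorem \ref{theo-rounds}, the $o(1)$ term tends to zero as $\eps\to0$, uniformly in $n$.

\begin{theo}\label{theo-main}
For $n\geq 25\log(1/\eps)$ we have
$$Q_1(\F_2^n,\eps)=\eps^{-C/2+o(1)}.$$
The upper bound is attained by a tester with one-sided error that makes $O(\eps^{-C/2})$ queries.
\end{theo}

So two-sided error does not improve the exponent. The upper bound is a short second moment argument based on Theorem \ref{theo-fl}. The lower bound is the case $r=1$ of the next theorem.

\begin{theo}\label{theo-rounds}
Fix $r\geq1$. For $n\geq 25\log(1/\eps)$ we have $Q_r(\F_2^n,\eps)\geq\eps^{-C/(2r)+o(1)}$.
\end{theo}

In cyclic groups the same method gives a superpolynomial bound.

\begin{theo}\label{theo-cyclic}
There is an absolute constant $b>0$ with the following property. If $0<\eps<1$ and $1\leq r\leq b\log(1/\eps)$, then for every prime $N$ that is sufficiently large in terms of $\eps$,
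$$Q_r(\Z/N\Z,\eps)\geq 2^{\,b(\log(1/\eps)/r)^2}.$$
\end{theo}

In particular, a tester that works in all finite abelian groups with $\mathrm{poly}(1/\eps)$ queries needs $\Omega(\sqrt{\log(1/\eps)})$ rounds, even with two-sided error. These bounds deteriorate as $r$ grows. A different construction handles unlimited adaptivity.

\begin{theo}\label{theo-adaptive}
For $n\geq 2\log(1/\eps)$ and sufficiently small $\eps$ we have $Q(\F_2^n,\eps)=\Omega(\eps^{-3/2})$.
\end{theo}

We do not determine the exponent for adaptive two-sided testers. Our results only place it between $3/2$ and $C/2$.

\begin{quest}
What is the exponent of $1/\eps$ in $Q(\F_2^n,\eps)$ for large $n$? Is $Q(\Z/N\Z,\eps)$ bounded by a polynomial in $1/\eps$?
\end{quest}

Let us explain what has to be added to the one-sided constructions. Those constructions pull back a tri-colored sum-free set along a random linear map, and the tester has to find a triangle. For two-sided error we also need a triangle-free set that looks the same to the tester. We obtain it by keeping just one of the three parts of each triple in the sum-free set. A second difficulty is that one round of queries may reveal the linear map. We therefore iterate the construction along a tree, with a fresh random map at every node, and show that a tester can descend only one level per round. This is in the spirit of the pointer chasing bounds of Nisan and Wigderson \cite{nw}. Independent randomization at each node of a tree of solution-free sets was used for a different purpose by Shmerkin \cite{shmerkin}.

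The following definition isolates what we need at a single node. Fix disjoint sets $D_1,D_2,D_3\su G$ with union $D$, such that every triangle in $D$ has one point in each of them. For $x\in D_k$ we call $k$ the \emph{color} of $x$ and denote it by $k(x)$. An \emph{$(m,\kappa,\lambda)$-sieve} is a random function $\varphi:D\to[m]\cup\{*\}$ with the following properties.
\begin{itemize}
\item[(i)] If $(x,y,z)$ is a triangle in $D$ and none of $\varphi(x),\varphi(y),\varphi(z)$ is $*$, then $\varphi(x)=\varphi(y)=\varphi(z)$.
\item[(ii)] For distinct $u,v\in D$ we have $\Prb[\varphi(u)=\varphi(v)\neq *]\leq\kappa$. Moreover, $\Prb[\varphi(v)=a\mid\varphi(u)=a]\leq\lambda$ for every possible value $a\in[m]$ of $\varphi(u)$.
\item[(iii)] For distinct $u,v,v'\in D$ and every possible value $a\in[m]\cup\{*\}$ of $\varphi(u)$,
$$\Prb\big[\varphi(v)=\varphi(v')\notin\{a,*\}\ \big|\ \varphi(u)=a\big]\leq\kappa.$$
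\end{itemize}
For $w=(i_1,\dots,i_r)\in[m]^r$, the \emph{cell} of $w$ is the random set $\{x\in D:\varphi_j(x)=i_j\text{ for all }j\in[r]\}$, where $\varphi_1,\dots,\varphi_r$ are independent copies of $\varphi$.

\begin{propo}\label{propo-sieve}
Let $\varphi$ be an $(m,\kappa,\lambda)$-sieve with $m\geq160$, and let $r\geq1$ and $\gamma>0$. Suppose that for each $w\in[m]^r$, the cell of $w$ is $\gamma$-far from triangle-free with probability at least $1-1/(20m^r)$. Then for every $\eps\leq\gamma m^r/6$, the number $q=Q_r(G,\eps)$ satisfies
$$q^2\kappa+q\lambda>\frac15.$$
\end{propo}

We prove Proposition \ref{propo-sieve} in Section \ref{sect2}. In Section \ref{sect3} we construct two sieves and deduce Theorems \ref{theo-rounds} and \ref{theo-cyclic}. Section \ref{sect4} contains the proof of Theorem \ref{theo-adaptive}, and Section \ref{sect5} completes the proof of Theorem \ref{theo-main}.

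\textit{Notation.} We write $\log$ for the base 2 logarithm, $\ln$ for the natural logarithm, and $[m]$ for $\{1,\dots,m\}$. The distance from a real number $t$ to the nearest integer is $\|t\|$. The three nonzero vectors of $\F_2^2$ are $e_1,e_2,e_3$.

\section{Proof of Proposition \ref{propo-sieve}}\label{sect2}

Consider the rooted tree whose nodes of depth $j$ are the words in $[m]^j$, for $0\leq j\leq r$. To each node $w$ of depth less than $r$, attach an independent copy $\varphi_w$ of $\varphi$. Every point of $D$ \emph{reaches} the root. If $x$ reaches a node $w$ of depth less than $r$ and $\varphi_w(x)=i\neq*$, then $x$ also reaches the child $wi$.

Independently of everything else, give each leaf $w$ a label $\sigma_w\in\{0,1\}^3$. We do this in one of two ways.
\begin{itemize}
\item Under $\Prb_\yes$, each label is uniformly distributed on $\{(1,0,0),(0,1,0),(0,0,1)\}$.
\item Under $\Prb_\no$, each label is $(1,1,1)$ with probability $1/3$, and $(0,0,0)$ otherwise.
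\end{itemize}
In both cases any single coordinate of a label equals $1$ with probability $1/3$. Let $A$ be the set of all $x\in D$ that reach a leaf $w$ with $\sigma_w(k(x))=1$.

\begin{lem}\label{lem-far}
Under $\Prb_\yes$, the set $A$ is always triangle-free. Under $\Prb_\no$, it is $\eps$-far from triangle-free with probability at least $9/10$.
\end{lem}

\begin{proof}
By (i) and induction on the depth, the three points of a triangle in $A$ reach the same leaf $w$. They have three different colors, so $\sigma_w=(1,1,1)$. This never happens under $\Prb_\yes$.

Let $D(w)$ be the set of points that reach the leaf $w$. These sets are pairwise disjoint, and $D(w)$ is distributed as the cell of $w$. So with probability at least $19/20$, all of them are $\gamma$-far from triangle-free. Under $\Prb_\no$, Chebyshev's inequality shows that at least $m^r/6$ leaves have label $(1,1,1)$, except with probability at most $8/m^r\leq1/20$. For each of these leaves $D(w)\su A$. If both events occur, then $A$ is $(\gamma m^r/6)$-far from triangle-free.
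\end{proof}

Now fix a deterministic algorithm that makes at most $q$ queries in $r$ rounds. We may assume that it queries distinct points of $D$. The \emph{record} after round $j$ consists of:
\begin{itemize}
\item the entire function $\varphi_w$, for every node $w$ of depth less than $j$;
\item the value $\varphi_w(x)$, for every point $x$ queried so far and every non-leaf node $w$ that $x$ reaches;
\item the answers to all queries so far.
\end{itemize}
The record after round $0$ is empty. Say that round $j$ \emph{fails} if, at its end, some node of depth $j$ is reached by two of the points queried so far. A record is \emph{good} if no round has failed. In a good record after round $j$, every node of depth at least $j$ is reached by at most one queried point.

The queries in each round are determined by the earlier answers. Hence the event that a given record occurs is an intersection of events, each of which concerns a single $\varphi_w$ or a single $\sigma_w$. We use this observation in both of the following claims.

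\begin{claim}\label{claim-fail}
Under either distribution, the probability that some round fails is at most $q^2\kappa+q\lambda$.
\end{claim}

\begin{proof}
Condition on a good record after round $j-1$. This determines the $q_j$ points queried in round $j$. It also determines which node of depth $j-1$, if any, each of them reaches.

Let $w$ be a node of depth $j-1$. If no earlier query reaches $w$, then $\varphi_w$ still has its original distribution. Otherwise exactly one earlier query $u$ reaches $w$, and $\varphi_w$ is distributed as $\varphi$ conditioned on $\varphi(u)=a$, for some $a$.

Round $j$ fails only if, at some such node $w$, two queried points receive the same value in $[m]$ from $\varphi_w$. There are two ways in which this can happen. A new point may receive the value $a\neq*$ of the earlier query, and by (ii) this has probability at most $\lambda$ for each new point. Alternatively, two new points may receive a common value in $[m]$ that no earlier query received at $w$. By (ii) and (iii), this has probability at most $\kappa$ for each pair of new points.

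So round $j$ fails with conditional probability at most $q_j^2\kappa+q_j\lambda$. Since $q_1+\dots+q_r\leq q$ in every run, taking expectations and summing over $j$ proves the claim.
\end{proof}

\begin{claim}\label{claim-same}
Every good record after round $r$ has the same probability under $\Prb_\yes$ and $\Prb_\no$.
\end{claim}

\begin{proof}
The functions $\varphi_w$ have the same law under both distributions. In a good record, each leaf $w$ is reached by at most one query. So the record prescribes at most one coordinate of each $\sigma_w$, and a single coordinate has the same law under both distributions.
\end{proof}

By Claims \ref{claim-fail} and \ref{claim-same}, the probabilities that the algorithm accepts under $\Prb_\yes$ and $\Prb_\no$ differ by at most $q^2\kappa+q\lambda$. Averaging over the random choices of the algorithm gives the same bound for randomized algorithms.

On the other hand, by Lemma \ref{lem-far}, an $\eps$-tester accepts with probability at least $2/3$ under $\Prb_\yes$ and at most $1/3+1/10$ under $\Prb_\no$. The difference exceeds $1/5$, which proves Proposition \ref{propo-sieve}.

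\section{Proof of Theorem \ref{theo-rounds} and Theorem \ref{theo-cyclic}}\label{sect3}

A \emph{tri-colored sum-free set} of size $m$ is a family of triples $(a_{i,1},a_{i,2},a_{i,3})$, $i\in[m]$, such that $a_{i,1}+a_{j,2}+a_{l,3}=0$ if and only if $i=j=l$. For each $k$, the elements $a_{i,k}$ are then distinct. Fu and Kleinberg \cite{fukleinberg} constructed such sets in $\F_2^d$ of size
\begin{equation}\label{eq-size}
m=2^{(1-c)d+o(d)}.
\end{equation}
See also Kleinberg, Sawin and Speyer \cite{kss}.

\begin{proof}[Proof of Theorem \ref{theo-rounds}]
Fix $0<\xi<1$, let $\eps$ be sufficiently small in terms of $r$ and $\xi$, and put
$$d=\left\lfloor\frac{(1-\xi)\log(1/\eps)}{cr}\right\rfloor.$$
Since $2/c<25$, we have $n\geq2rd+7$. Take a tri-colored sum-free set in $\F_2^d$ satisfying \eqref{eq-size}.

Let $D_k$ consist of the vectors in $\F_2^n$ whose first two coordinates form $e_k$. Three nonzero vectors of $\F_2^2$ sum to zero only if they are distinct, so every triangle in $D$ has one point of each color. Let $L:\F_2^n\to\F_2^d$ be a uniformly random linear map. For $x\in D$, set $\varphi(x)=i$ if $Lx=a_{i,k(x)}$, and set $\varphi(x)=*$ if there is no such $i$.

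We check that $\varphi$ is an $(m,m4^{-d},2^{-d})$-sieve. Property (i) is the sum-free property. Two distinct points of $D$ are linearly independent, so their images are independent and uniform, and (ii) follows. Three distinct points $u,v,v'\in D$ are either linearly independent or sum to zero. In the first case their images are independent, and (iii) follows. In the second case, $\varphi(v)=\varphi(v')=i\in[m]$ implies $\varphi(u)=i$, so the probability in (iii) is zero.

Next we examine a cell. The first two coordinates, together with the $r$ independent copies of $L$, define a linear map $\F_2^n\to\F_2^{2+rd}$. It is surjective unless some nontrivial linear combination of its coordinates vanishes. This has probability at most $2^{2+rd-n}\leq1/(20m^r)$. If the map is surjective, its kernel $H$ has size $2^{n-rd-2}$, and the cell is a union of three cosets of $H$ that sum to zero, one of each color. Taking one point from each coset gives $|H|^2$ triangles, and every point lies in $|H|$ of them. So the cell is $\gamma$-far from triangle-free with $\gamma=2^{-rd-2}$.

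By \eqref{eq-size} we have $\gamma m^r/6=2^{-crd+o(d)}\geq\eps$. Proposition \ref{propo-sieve} now gives
$$Q_r(\F_2^n,\eps)\geq\min\left\{\frac{2^d}{\sqrt{10m}},\ \frac{2^d}{10}\right\}=2^{(1+c)d/2+o(d)}=\eps^{-(1-\xi)C/(2r)+o(1)}.$$
As $\xi$ was arbitrary, the theorem follows.
\end{proof}

For cyclic groups we use Behrend's theorem \cite{behrend}: there is an absolute constant $K>0$ such that, for every $M\geq2$, some set $\{b_1,\dots,b_m\}\su[M]$ of size $m\geq M2^{-K\sqrt{\log M}}$ contains no non-trivial three-term arithmetic progression. Fix such a set, and let $N$ be a prime that is sufficiently large in terms of $M$ and $r$.

Put $(t_1,t_2,t_3)=(1/7,2/7,4/7)$ and
$$D_k=\{x\in\Z/N\Z:\|x/N-t_k\|\leq1/50\}.$$
Three terms from $\{1,2,4\}$ sum to $0$ modulo $7$ only if they are distinct, and $3/50<1/7$. Hence every triangle in $D$ has one point of each color. Let
$$\alpha_{i,1}=\alpha_{i,2}=\frac{b_i}{4M},\qquad\alpha_{i,3}=-\frac{2b_i}{4M},\qquad\rho=\frac1{16M}.$$
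Choose $\theta,s_1,s_2\in\Z/N\Z$ independently and uniformly, and put $s_3=-s_1-s_2$. For $x\in D$, let $\psi(x)=\theta x+s_{k(x)}$. Set $\varphi(x)=i$ if $\|\psi(x)/N-\alpha_{i,k(x)}\|\leq\rho$, and set $\varphi(x)=*$ if there is no such $i$. For a fixed color the arcs are disjoint, so $\varphi$ is well defined.

\begin{lem}\label{lem-cyclic-sieve}
The function $\varphi$ is an $(m,1/M,1/M)$-sieve.
\end{lem}

\begin{proof}
The values of $\psi$ on a triangle in $D$ sum to zero. Unless $i=j=l$, we have $0<|b_i+b_j-2b_l|<2M$, and therefore $\|\alpha_{i,1}+\alpha_{j,2}+\alpha_{l,3}\|\geq1/(4M)>3\rho$. This proves (i).

For distinct $u,v\in D$, the values $\psi(u)$ and $\psi(v)$ are independent and uniform. For points of the same color this holds because $N$ is prime. For points of different colors it holds because any two of the $s_k$ are independent. Each arc contains at most $3\rho N$ residues, so both probabilities in (ii) are at most $3\rho$.

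For (iii) we distinguish three cases.
\begin{itemize}
\item Suppose that $v$ and $v'$ have the same color. The event in (iii) implies $\|\theta(v-v')/N\|\leq2\rho$. The residue $\theta(v-v')$ is uniform and independent of $\psi(u)$, so the conditional probability is at most $5\rho$.
\item Suppose that $v$ and $v'$ have different colors and $u+v+v'\neq0$. Then the linear map $(\theta,s_1,s_2)\mapsto(\psi(u),\psi(v),\psi(v'))$ is invertible. The three values are thus independent, and the conditional probability is at most $3\rho$.
\item Suppose that $u+v+v'=0$. If $a\neq*$, then the conditional probability is zero by (i). If $a=*$, it is at most $3\rho/\Prb[\varphi(u)=*]\leq3\rho/(1-3\rho m)\leq6\rho$.
\end{itemize}
Since $6\rho\leq1/M$, the lemma follows.
\end{proof}

\begin{lem}\label{lem-cyclic-cell}
Let $\gamma=(\rho/4)^r/200$. Each cell is $\gamma$-far from triangle-free with probability at least $1-2/(\gamma N)$.
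\end{lem}

\begin{proof}
Let $w=(i_1,\dots,i_r)$, and let $\psi_j$ and $\theta_j$ belong to the $j$-th copy of the sieve. For $k\in\{1,2\}$ we look for a point $u_k$ with
\begin{equation}\label{eq-base}
\|u_k/N-t_k\|\leq\frac1{200}\qquad\text{and}\qquad\|\psi_j(u_k)/N-\alpha_{i_j,k}\|\leq\frac\rho4\quad\text{for all }j\in[r].
\end{equation}
At least $N/200$ points satisfy the first condition. Each of them satisfies the remaining conditions with probability at least $(\rho/4)^r$, and these events are pairwise independent. By Chebyshev's inequality, $u_k$ fails to exist with probability at most $1/(\gamma N)$. Assume from now on that $u_1$ and $u_2$ exist. Then $u_3=-u_1-u_2$ satisfies \eqref{eq-base} for $k=3$, with both bounds doubled.

Let $T$ be the set of $h\in\Z/N\Z$ with $\|h/N\|\leq1/200$ and $\|\theta_jh/N\|\leq\rho/4$ for all $j$. By averaging, some box in $(\mathbb{R}/\Z)^{r+1}$ with side lengths $1/200,\rho/4,\dots,\rho/4$ contains $(h,\theta_1h,\dots,\theta_rh)/N$ for at least $\gamma N$ values of $h$. Subtracting one of these values from all of them shows that $|T|\geq\gamma N$.

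For every $h\in T$, the triple $(u_1+h,u_2+h,u_3-2h)$ is a triangle in the cell. Since $N$ is odd and the three positions have different colors, no point lies in two of these triangles. So at least $\gamma N$ deletions are needed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-cyclic}]
Put $\ell=\log(1/\eps)/((K+17)r)$ and $M=\lfloor2^{\ell^2}\rfloor$. If $b$ is small enough, then $\ell$ is large, and so $m\geq160$. With $\gamma$ as in Lemma \ref{lem-cyclic-cell},
$$\frac{\gamma m^r}6=\frac1{1200}\left(\frac m{64M}\right)^r\geq2^{-(K+17)r\sqrt{\log M}}\geq\eps.$$
For large $N$, Lemmas \ref{lem-cyclic-sieve} and \ref{lem-cyclic-cell} allow us to apply Proposition \ref{propo-sieve}. It gives $2q^2/M>1/5$ for $q=Q_r(\Z/N\Z,\eps)$. Thus $q>\sqrt{M/10}\geq2^{\ell^2/4}$, which is the desired bound if $b$ is small enough.
\end{proof}

\section{Proof of Theorem \ref{theo-adaptive}}\label{sect4}

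We first work with three sets $X,Y,Z\su V=\F_2^d$, where $N=2^d$ is sufficiently large. A query asks whether a given point belongs to a given one of the three sets. Put
$$p=N^{-1/2}\qquad\text{and}\qquad\pi=(1-1/N)^N,$$
so that $1/4\leq\pi\leq1/e$. A \emph{$p$-random} subset contains each element independently with probability $p$. Under both of the following distributions, $X$ and $Y$ are independent $p$-random subsets of $V$.
\begin{itemize}
\item Under $\Prb_\yes$, the set $Z$ is a $p$-random subset of $V\setminus(X+Y)$.
\item Under $\Prb_\no$, the set $Z$ is a $\pi p$-random subset of $V$, independent of $X$ and $Y$.
\end{itemize}
Under $\Prb_\yes$ there is no triangle in $X\times Y\times Z$. The factor $\pi$ is the probability that a given point lies outside $X+Y$.

\begin{lem}\label{lem-random-far}
Under $\Prb_\no$, with probability at least $9/10$, removing all triangles from $X\times Y\times Z$ requires at least $\sqrt N/2000$ deletions in total.
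\end{lem}

\begin{proof}
Let $T$ be the number of triangles in $X\times Y\times Z$, so that $\mu=\E T=\pi\sqrt N$. Let $S$ be the sum, over the points of the three sets, of the square of the number of triangles using that point.

Given that a particular triangle is present, each of the $3(N-1)$ triangles that agree with it in exactly one position is present with probability at most $p^2=1/N$. All other triangles are independent of it. Hence $\operatorname{Var}T\leq4\mu$ and $\E S\leq6\mu$. By the inequalities of Chebyshev and Markov, with probability at least $9/10$ we have both $T\geq\mu/2$ and $S\leq120\mu$. If $R$ deletions remove all triangles, then $T\leq\sqrt{RS}$ by Cauchy--Schwarz. So $R\geq\mu/480\geq\sqrt N/2000$.
\end{proof}

\begin{lem}\label{lem-adaptive}
For every adaptive algorithm that makes at most $N^{3/4}/400$ queries,
$$\Prb_\no[\text{reject}]-\Prb_\yes[\text{reject}]\leq\frac1{10}.$$
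\end{lem}

We may assume that the algorithm is deterministic and never repeats a query. Put $q=N^{3/4}/400$ and $t=N^{1/4}/20$. The \emph{transcript} of a run is the sequence of queries and answers. Write $X^+,Y^+,Z^+$ for the sets of points with positive answers, and $Z^-$ for the set of points found not to be in $Z$. Call a transcript \emph{typical} if it has at most $t$ positive answers and $X^+\times Y^+\times Z^+$ contains no triangle.

\begin{claim}\label{claim-typical}
Under $\Prb_\no$, the transcript is typical with probability at least $1-1/20-1/400$.
\end{claim}

\begin{proof}
Given the past, each answer is positive with probability at most $p$. So there are more than $t$ positive answers with probability at most $qp/t=1/20$.

Call a query \emph{dangerous} if at most $t$ positive answers precede it and a positive answer to it would complete a triangle. A dangerous query is determined by two of the first $\lfloor t\rfloor$ positive answers, so every run has at most $t^2$ of them. The probability that one of them receives a positive answer is therefore at most $t^2p=1/400$.
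\end{proof}

Now fix a typical transcript. As the algorithm is deterministic, the probability of this transcript is the probability that $X,Y,Z$ agree with its answers. The answers concerning $X$ and $Y$ have the same probability under both distributions. We condition on these answers, and write $\Prb$ and $\E$ for the resulting law of $(X,Y)$. This is again a product measure. We will use Harris's inequality \cite{harris}: under a product measure, decreasing events are positively correlated with each other and negatively correlated with increasing events.

Let $H_z$ be the event $z\notin X+Y$, let $H=\bigcap_{z\in Z^+}H_z$, and let $W$ be the number of $z\in Z^-$ for which $H_z$ holds. The conditional probabilities of the answers concerning $Z$, under $\Prb_\yes$ and $\Prb_\no$ respectively, are
\begin{equation}\label{eq-likelihood}
p^{|Z^+|}\,\Prb[H]\,\E\big[(1-p)^W\mid H\big]\qquad\text{and}\qquad(\pi p)^{|Z^+|}(1-\pi p)^{|Z^-|}.
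\end{equation}
The next two claims let us compare these quantities.

\begin{claim}\label{claim-holes}
We have $\Prb[H]\geq(1-1/400)\pi^{|Z^+|}$.
\end{claim}

\begin{proof}
Let $z\in Z^+$. The event $H_z$ says that none of the $N$ pairs $(x,x+z)$ lies in $X\times Y$, and these $N$ conditions are independent. Since the transcript is typical, no such pair lies in $X^+\times Y^+$. At most $t$ pairs have one entry known to be present, and each of these is absent with probability at least $1-p$. Every other pair is absent with probability at least $1-1/N$. Thus $\Prb[H_z]\geq\pi(1-p)^t$. The events $H_z$ are decreasing, so
$$\Prb[H]\geq\pi^{|Z^+|}(1-p)^{t^2}\geq(1-t^2p)\pi^{|Z^+|}.$$
Finally, $t^2p=1/400$.
\end{proof}

\begin{claim}\label{claim-janson}
For every $z\in Z^-$ we have $\Prb[H_z\mid H]\leq\pi+3tp$.
\end{claim}

\begin{proof}
We follow the proof of Janson's inequality by Boppana and Spencer \cite{bs}. Consider the pairs $(x,x+z)$ such that $x$ was not queried for $X$, the point $x+z$ was not queried for $Y$, and
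\begin{equation}\label{eq-free}
x\notin Y^++Z^+\qquad\text{and}\qquad x+z\notin X^++Z^+.
\end{equation}
There are at least $N-q-t^2\geq N-2q$ such pairs. Put them in any order.

Fix one of these pairs, and let $B$ be the event that it lies in $X\times Y$. Let $F$ be the event that $H$ holds and none of the earlier pairs lies in $X\times Y$. Then $F$ is a conjunction of conditions of the form $(x',y')\notin X\times Y$. Write $F=F_0\cap F_1$, where $F_1$ collects the conditions with $x'=x$ or $y'=x+z$, and $F_0$ collects the rest. The event $F_0$ is decreasing and independent of $B$.

Given $B$, the event $F_1$ says that $x+z'\notin Y$ and $x+z+z'\notin X$ for all $z'\in Z^+$. Since $z\notin Z^+$, these at most $2t$ memberships do not involve the two variables that determine $B$. By \eqref{eq-free}, none of them is known to hold. So by Harris's inequality, each of them holds with probability at most $p$ given $B$ and $F_0$. Therefore
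$$\Prb[B\mid F]\geq\Prb[B\cap F_1\mid F_0]=p^2\,\Prb[F_1\mid B\cap F_0]\geq\frac{1-2tp}N.$$
Multiplying over all the pairs, and using $e^{-1}\leq\pi e^{2/N}$, we obtain
$$\Prb[H_z\mid H]\leq\left(1-\frac{1-2tp}N\right)^{N-2q}\leq\exp\left(-1+2tp+\frac{2q}N\right)\leq\pi e^{3tp}\leq\pi+3tp.$$
Here we used that $2q/N=tp/10$ and that $N$ is large.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-adaptive}]
By Claim \ref{claim-janson}, $\E[W\mid H]\leq\pi|Z^-|+3tpq$. Also $W\leq q$ and $1-p\geq e^{-p-p^2}$. Jensen's inequality now gives
$$\E\big[(1-p)^W\mid H\big]\geq\exp\big(-\pi p|Z^-|-3tp^2q-p^2q\big)\geq\left(1-\frac2{400}\right)(1-\pi p)^{|Z^-|},$$
because $3tp^2q=3/8000$ and $p^2q\leq1/400$.

Combining this with Claim \ref{claim-holes} and \eqref{eq-likelihood}, we see that every typical transcript is at least $1-3/400$ times as likely under $\Prb_\yes$ as under $\Prb_\no$. By Claim \ref{claim-typical}, the difference in the lemma is therefore at most $1/20+1/400+3/400<1/10$.
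\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-adaptive}]
Let $d$ be the largest integer with $2^{d/2}\leq1/(8000\eps)$. Then $d+2\leq n$, so we can write $\F_2^n=\F_2^2\times V\times U$. Given $X,Y,Z\su V$, let
$$A=(\{e_1\}\times X\times U)\cup(\{e_2\}\times Y\times U)\cup(\{e_3\}\times Z\times U).$$
A query to $A$ can be answered with at most one query to $X$, $Y$ or $Z$. Under $\Prb_\yes$, the set $A$ is triangle-free.

Suppose that the conclusion of Lemma \ref{lem-random-far} holds and that deleting a set $R$ makes $A$ triangle-free. For a uniformly random triangle $(u_1,u_2,u_3)$ of $U$, the three slices $\{e_k\}\times V\times\{u_k\}$ carry a copy of $X,Y,Z$. Together they must contain at least $\sqrt N/2000$ points of $R$. Taking expectations gives $|R|\geq|U|\sqrt N/2000$, and so
$$\frac{|R|}{2^n}\geq\frac1{8000\sqrt N}\geq\eps.$$

An $\eps$-tester therefore rejects with probability at least $(9/10)(2/3)=3/5$ under $\Prb_\no$, and at most $1/3$ under $\Prb_\yes$. By Lemma \ref{lem-adaptive}, it makes more than $N^{3/4}/400=\Omega(\eps^{-3/2})$ queries.
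\end{proof}

\section{Proof of Theorem \ref{theo-main}}\label{sect5}

The lower bound is Theorem \ref{theo-rounds} with $r=1$. For the upper bound, we first pass to subsets in which no point lies in too many triangles. The deletion procedure that achieves this is taken from Fox and Lov\'asz \cite{foxlovasz} and Fox, Lov\'asz and Sauermann \cite[Section 4]{fls}. In this section $N=2^n$, and we put
$$\eta=\frac\eps3,\qquad\delta_0=\left(\frac\eta2\right)^C,\qquad\Theta=\frac{8\ln(1/\delta_0)}\eta.$$

\begin{lem}\label{lem-regular}
Suppose that $\eta N\geq2$ and that $A\su\F_2^n$ is $\eps$-far from triangle-free. Then there are $X,Y,Z\su A$ and $\delta\geq\delta_0$ such that $X\times Y\times Z$ contains exactly $\delta N^2$ triangles, and each point of $X$, $Y$ or $Z$ occurs in its position in at most $\Theta\delta N$ of them.
\end{lem}

\begin{proof}
Deleting all points of a maximal family of disjoint triangles makes $A$ triangle-free. So such a family has at least $\eta N$ members.

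Start with $X=Y=Z=A$. As long as some point of one of these sets occurs in more than a $\Theta/N$ fraction of the current triangles, delete it from that set. After at most $\eta N/2$ deletions, at least $\eta N/2$ disjoint triangles remain. By Theorem \ref{theo-fl}, at least $\delta_0N^2$ triangles then remain.

If the procedure made $\lfloor\eta N/2\rfloor\geq\eta N/4$ deletions, at most $e^{-\Theta\eta/4}N^2=\delta_0^2N^2$ triangles would remain, a contradiction. So it stops earlier, and the final sets have the required properties.
\end{proof}

Let $s=2^d$ be the smallest power of two with $s\geq\max\{\sqrt{6/\delta_0},18\Theta\}$. Then $s=O(\eps^{-C/2})$. If $N\leq s$, the tester queries every point. So assume that $N>s$, which implies $\eta N\geq2$.

The tester picks $x,y\in\F_2^n$ and a linear map $L:\F_2^d\to\F_2^n$, independently and uniformly. It queries the at most $3s$ points $x+Lu$, $y+Lu$ and $x+y+Lu$ with $u\in\F_2^d$, and rejects if it sees a triangle in $A$. This tester is non-adaptive and has one-sided error.

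Suppose that $A$ is $\eps$-far from triangle-free, and take $X,Y,Z$ and $\delta$ from Lemma \ref{lem-regular}. For $u,v\in\F_2^d$, the triple
$$\tau_{u,v}=\big(x+Lu,\ y+Lv,\ x+y+L(u+v)\big)$$
is a uniformly random triangle of $\F_2^n$, independent of $L$. Let $W$ count the pairs $(u,v)$ with $\tau_{u,v}\in X\times Y\times Z$. Then $\E W=\delta s^2$.

Consider two distinct pairs $(u,v)$ and $(u',v')$. If $u+u'$ and $v+v'$ are linearly independent, then $\tau_{u,v}$ and $\tau_{u',v'}$ are independent. For each $(u,v)$ there are fewer than $3s$ other pairs $(u',v')$ for which this fails. For such a pair the two triples agree in a fixed position, and given $\tau_{u,v}$, the triple $\tau_{u',v'}$ is uniform among the $N$ triangles with that entry in that position. So if $\tau_{u,v}$ lies in $X\times Y\times Z$, then so does $\tau_{u',v'}$ with probability at most $\Theta\delta$. Hence $\operatorname{Var}W\leq(1+3s\Theta\delta)\E W$, and Chebyshev's inequality gives
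$$\Prb[W=0]\leq\frac1{\delta s^2}+\frac{3\Theta}s\leq\frac13.$$
The tester thus rejects with probability at least $2/3$. This completes the proof of Theorem \ref{theo-main}.

\end{document}
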